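# A constant number of input–output pairs suffices to learn elliptic, parabolic and hyperbolic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the solution operator of a linear second-order elliptic, parabolic or hyperbolic equation can be learned to any accuracy from a number of input–output pairs that does not depend on the accuracy. This holds in every dimension, on every bounded domain, and for coefficients that are merely bounded and measurable in space. The inputs are independent samples of a Gaussian process, and the adjoint is never queried. Errors of size $\delta$ in the responses cause an operator-norm error $O(\delta^\alpha)$. The best previous bounds were polylogarithmic in the accuracy for elliptic equations and polynomial for parabolic and hyperbolic ones. For hyperbolic equations we need slightly more time regularity than the energy estimate requires. Without it, no finite number of noisy pairs suffices.

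## 1. Introduction

### Previous results

Let $L$ be an unknown linear differential operator with solution operator $S$. How many pairs $(f,Sf)$ are needed to approximate $S$ within $\varepsilon$? The best bounds known to us are as follows, omitting factors that measure the quality of the inputs.

| Equation | Number of pairs | Conditions |
|---|---|---|
| Elliptic (Schäfer–Owhadi [21]) | $O(\log^{d+1}\frac1\varepsilon)$ | self-adjoint and positive, designed inputs |
| Elliptic (Boullé–Halikias–Townsend [9]) | about $\log^5\frac1\varepsilon$ | self-adjoint, $d=3$, Gaussian inputs |
| Elliptic (Gallmeier–Otto [14]) | $O(\log^{d+1}\frac1\varepsilon)$ | asymptotically smooth Green's function, no adjoint needed |
| Parabolic (Boullé–Kim–Shi–Townsend [10]) | $O(\varepsilon^{-(d+2)/2}\log\frac1\varepsilon)$ | adjoint queries, $L^1$ error of the kernel |
| Hyperbolic (Wang–Townsend [22]) | $O(\varepsilon^{-7}\log\frac1\varepsilon)$ | $d=1$, $C^1$ coefficients, adjoint queries, singular value gaps |

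Querying a basis of low frequencies, as in [7], also gives polynomial bounds. The authors of [9] expected their rate to be near-optimal. Wang and Townsend left higher dimensions and rough coefficients open, and doubted that hierarchical methods could reach a sublinear rate.

Finitely many solutions were known to identify finite-dimensional families of equations [8]. They also identify regular coefficients wherever the derivatives of the solutions satisfy a pointwise nondegeneracy condition [1, 4]. Neither approach applies to measurable coefficients.

### Setting

Let $d\ge1$, let $\Omega\subset(0,1)^d$ be any open set, and put
$$\mathcal Au=-\nabla\cdot(A\nabla u)+b\cdot\nabla u+qu .$$
The coefficients are real and measurable, with
$$\xi\cdot A\xi\ge\Lambda^{-1}|\xi|^2,\qquad |A|\le\Lambda,\qquad |b|,|q|\le M .$$
Here $\nabla$ is the spatial gradient. Time-dependent coefficients are taken to be defined for all $t\in\mathbb R$. We impose zero Dirichlet and initial data and consider four types of operators.

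- **(E)** $L=\mathcal A$, assumed invertible with $\|L^{-1}\|_{H^{-1}\to H^1_0}\le M$.
- **(P)** $L=\partial_t+\mathcal A$, with coefficients measurable in $(t,x)$.
- **(H)** $L=\rho(x)\partial_t^2+\mathcal A$, where $M^{-1}\le\rho\le M$ and $A$ is symmetric. For some $\gamma\in(0,\frac12]$, the functions $\partial_tA,b,q$ have norm at most $M$ in $C^\gamma(\mathbb R;L^\infty(\Omega))$.
- **(W)** $\Omega=(0,1)$ and $L=\partial_t^2-\partial_x(A\partial_x)+q$, where $A,A_x,q$ have $C^1$ norm at most $M$. This is the class of operators in [22].

We call (H) and (W) *hyperbolic*, and set $\gamma=\frac12$ for types other than (H). Type (H) includes all time-independent bounded measurable media.

Let $D=\Omega$ in case (E) and $D=(0,1)\times\Omega$ otherwise. Let $n=\dim D$, $O=(0,1)^n$ and $X=H^1(O)$. Inputs are functions on $O$, and $S:L^2(O)\to L^2(D)$ solves $Lu=f|_D$.

Training inputs are drawn from a centered Gaussian measure $\nu$ on $X$ whose Cameron–Martin space $\mathcal H$ is dense in $L^2(O)$. We say that $\nu$ has *index $s$* if $H^s(O)$ embeds continuously in $\mathcal H$. Every Matérn process with smoothness parameter greater than $1$ has a finite index.

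### Results

**Theorem 1.** There is an integer $m_0\le C(d,\gamma)\Lambda^{3d+6}$, depending only on $d,\gamma,\Lambda$, with the following property. Let $L$ be of type (E), (P), (H) or (W), let $m\ge m_0$, and let $f_1,\dots,f_m$ be independent samples of $\nu$.

(a) Suppose that $\nu$ has index $s$, and let $0<\delta<1$. With probability at least $1-C\delta^{1/3}$, for all data satisfying $\|\tilde u_i-Sf_i\|_{L^2(D)}\le\delta$, the algorithm of Section 2 returns an operator $\hat S$ with
$$\|\hat S-S\|_{L^2\to L^2}\le C\delta^{\alpha},\qquad \alpha=\frac{\gamma^2}{72(s+n)} .$$
The constant $C$ depends only on $d,\gamma,\Lambda,M,m,\nu$.

(b) For any $\nu$ as above, almost surely the pairs $(f_i,Sf_i)$ determine $S$. That is, if $L'$ has the same type, domain and $\gamma$, with any constants $\Lambda',M'$, and $S'f_i=Sf_i$ for all $i\le m$, then $S'=S$.

With exact data one may take $\delta$ as small as one likes, so the same $m$ pairs give every accuracy.

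The energy estimate for (H) remains valid when $\gamma=0$, but learning then becomes impossible.

**Theorem 2.** Consider $L_b=\partial_t^2-\partial_x^2+b(t,x)\partial_x$ on $(0,1)^2$, with $b$ smooth and $|b|\le1$. There is $\varepsilon_0>0$ with the following property. Fix $m\in\mathbb N$ and $\delta>0$, and consider any adaptive randomized algorithm that makes $m$ forward queries. There are a coefficient $b$ and a way of answering the queries with $L^2$ errors at most $\delta$ such that
$$\mathbb P\{\|\hat S-S_b\|_{L^2\to L^2}\le\varepsilon_0\}<0.01 .$$

### Method and credits

On each small cell, the algorithm forms a linear combination of the training pairs whose input matches the new forcing and whose response matches those on neighbouring cells. It then glues the responses together.

For this to work, solutions must be approximable on cells of size $h$, with error $o(h^2)$, from spaces whose dimension is independent of $h$. For smooth solutions, quadratic polynomials would do. Our main step, Proposition 7, produces such spaces for measurable coefficients. For waves this requires smoothing the data in time on a scale slightly longer than $h$. The spaces depend on $L$, but the algorithm need not know them, because a few random solutions span all of them at once.

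Several ingredients come from earlier work.

- Deriving low rank from Caccioppoli's inequality goes back to [3, 5, 10].
- The determinant argument in Lemma 5 is a finite-scale form of the argument of Colding–Minicozzi [12] and Li [17] for harmonic functions of polynomial growth.
- Gluing is the partition of unity method [19], and mollifying coefficients in time is a device from [13].
- Gaussian range finding is from [15]. Local versions appear in [2, 11].
- Simulating a system by combining recorded trajectories is the idea behind Willems' fundamental lemma [20, 23]. Locality was used empirically for one-shot learning in [16].

**Notation.** We write $\|\cdot\|$ for the $L^2(D)$ norm and for the norm of an operator $X\to L^2(D)$, possibly vector-valued. Functions on $D$ are extended by zero. Inside $L^2$ norms and convolutions, inputs are first restricted to $D$. The restriction map is $\iota:X\to L^2(D)$, and $\|\cdot\|_R$ is the $L^2(R)$ norm. Constants $C$ are uniform over operators with the given bounds and never depend on $h$ or $\delta$.

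## 2. The algorithm

Fix a small dyadic number $h$ and a parameter $a>0$.

**Cells.** Let $r$ be dyadic. In case (E), an *$r$-cell* is a dyadic cube of side $r$. Otherwise it is the product of a dyadic time interval of length $\mu r^2$ with such a cube, where
$$\mu=1\ \text{ in case (P)},\qquad \mu=1/h\ \text{ in the hyperbolic cases}.$$
Let $\mathcal Q$ be the set of $h$-cells in $O$, so $|\mathcal Q|\le h^{-d-2}$. Write $Q'\sim Q$ if the closures meet, and $jQ$ for the concentric dilate of $Q$.

Fix a smooth partition of unity $(\phi_Q)_{Q\in\mathcal Q}$ on $\bar O$ with $\phi_Q$ supported in $2Q$. Each spatial derivative of $\phi_Q$ costs a factor $C/h$, and each time derivative a factor $C/(\mu h^2)$.

**Preprocessing.** In cases (E) and (P), put $Ju=u$ and $\Phi u=h^{-2}u$.

In the hyperbolic cases, fix $\eta\in C_c^\infty(0,1)$ with $\int\eta=1$ and $\int y\,\eta(y)\,dy=0$. Set
$$\kappa=\frac{1+\gamma/2}{1+\gamma}\in[\tfrac56,1),\qquad \tau=h^\kappa,\qquad (\psi_\tau*u)(t)=\int_0^1\psi(y)\,u(t-\tau y)\,dy,$$
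and put
$$Ju=\eta_\tau*u,\qquad \Phi u=(h^{-2}Ju,\ h^{-1}\partial_tJu,\ \partial_t^2Ju).$$
In all cases $\|Ju\|\le C\|u\|$ and $\|\Phi u\|\le Ch^{-2}\|u\|$.

**Prediction.** For functions $y_1,\dots,y_m$ and $c\in\mathbb R^m$, write $y[c]=\sum_ic_iy_i$. Call $c=(c_Q)_{Q\in\mathcal Q}$ *feasible* if $c_Q\in\mathbb R^m$ and $|c_Q|\le h^{-2a}$ for every $Q$. Given a new forcing $g\in L^2(O)$, minimize
$$\mathcal E(c)=\sum_Q\|f[c_Q]-g\|_Q^2+\sum_Q\sum_{Q'\sim Q}\Big(\|f[c_{Q'}-c_Q]\|_{3Q}^2+\|\Phi\tilde u[c_{Q'}-c_Q]\|_{3Q}^2\Big)$$
over feasible $c$. For any minimizer, output
$$\hat u(g)=\sum_Q\phi_Q\,J\tilde u[c_Q].$$

**The operator.** Take $a=\gamma/12$, choose $h$ with $\delta^{1/3}\le h<2\delta^{1/3}$, and let $K=\lfloor h^{-a/(s+n)}\rfloor$. Let $(g_l)$ be the real orthonormal Fourier basis of the trigonometric polynomials on $O$ with frequencies $|\mathbf k|_\infty\le K$. Let $\Pi_K$ be the orthogonal projection onto their span. Return
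$$\hat Sg=\sum_l\langle g,g_l\rangle\,\hat u(g_l).$$

The algorithm thus solves polynomially many sparse convex problems, each of size polynomial in $1/\delta$.

## 3. Energy estimates

Let $w$ be a finite-energy solution of $Lw=F+\nabla\cdot G$ with zero boundary and initial data. In cases (E) and (P),
$$\|w\|+\|\nabla w\|\le C(\|F\|+\|G\|).\tag{1}$$
In the hyperbolic cases, if $G(0)=0$ and $T\le1$, then
$$\|w_t(T)\|_{L^2(\Omega)}^2+\|\nabla w(T)\|_{L^2(\Omega)}^2\le C\int_0^T\big(\|F\|_{L^2(\Omega)}^2+\|G_t\|_{L^2(\Omega)}^2\big)\,dt .\tag{2}$$
To obtain (2), test with $w_t$, integrate $G\cdot\nabla w_t$ by parts in time, and apply Gronwall's inequality. Let $\|w\|_{\rm en}^2$ denote the supremum over $T\le1$ of the left side of (2).

Existence and uniqueness are classical [18, Ch. 3], and (2) holds uniformly for Galerkin approximations in space. The a priori hyperbolic bounds below are derived for these approximations, where the manipulations are legitimate, and pass to weak limits.

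Set $V_0=JS$. In the hyperbolic cases also set $V_j=\tau^j\partial_t^jV_0$, so that $V_jf=(\eta^{(j)})_\tau*Sf$ and $\|V_j\|+\|\nabla V_j\|\le C_j$. The first lemma says that smoothed responses almost solve the equation.

**Lemma 3.** In the hyperbolic cases, for every $j\ge0$,
$$LV_j=\mathbf 1_{j=0}\,\iota+F_j+\nabla\cdot(G_j+\tau B_j\nabla V_0)\quad\text{in }(-\infty,1)\times\Omega .$$
Here $B_j$ is a matrix field with $|B_j|\le M$ and $B_0=0$. The operators $F_j,G_j$ on $X$ are linear, $G_0f$ vanishes at $t=0$, and
$$\|F_j\|+h^{-1}\|G_j\|+\|\partial_tG_0\|\le C_jh^{\gamma/2}.$$

*Proof.* Let $\|f\|_X=1$ and $u=Sf$. All $O(\cdot)$ terms are measured in $L^2(D)$ and are linear in $f$. Since $\sup_t\|f(t)\|_{L^2}\le C$, time shifts of the zero extension satisfy
$$\|f(\cdot-\lambda)-f\|\le C\lambda^{1/2},\qquad 0<\lambda\le1.\tag{3}$$
Convolve $Lu=f$ with $(\eta^{(j)})_\tau$. By (3) and the time regularity of $b$ and $q$,
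$$LV_jf=\mathbf 1_{j=0}f+O(\tau^\gamma)+\nabla\cdot\Gamma_j,$$
where
$$\Gamma_j(t)=\int_0^1\eta^{(j)}(y)\big(A(t-\tau y)-A(t)\big)\nabla u(t-\tau y)\,dy .$$
Note that $\tau^\gamma\le h^{\gamma/2}$ and $\tau^{1+\gamma}=h^{1+\gamma/2}$.

*Case (H).* We first show that
$$\|\nabla u(\cdot-\lambda)-\nabla u\|\le C\lambda^\gamma.\tag{4}$$
Mollify $A,b,q,f$ in time with a nonnegative kernel supported in $(0,\lambda)$, and let $u^\lambda$ solve the resulting equation $L^\lambda u^\lambda=f^\lambda$. Then $\|u^\lambda\|_{\rm en}\le C$. The function $z=u^\lambda_t$ has zero initial data and satisfies
$$L^\lambda z=f^\lambda_t-b^\lambda_t\cdot\nabla u^\lambda-q_t^\lambda u^\lambda+\nabla\cdot(A^\lambda_t\nabla u^\lambda).$$
The quantities $\|f_t^\lambda\|$, $|b_t^\lambda|$, $|q_t^\lambda|$ and $|A^\lambda_{tt}|$ are at most $C\lambda^{\gamma-1}$. Moreover
$$\partial_t(A_t^\lambda\nabla u^\lambda)=A_{tt}^\lambda\nabla u^\lambda+A_t^\lambda\nabla z,\qquad |A^\lambda_t|\le M.$$
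So (2) and Gronwall's inequality give $\|z\|_{\rm en}\le C\lambda^{\gamma-1}$.

Next,
$$L(u-u^\lambda)=O(\lambda^\gamma)+\nabla\cdot\big((A-A^\lambda)\nabla u^\lambda\big).$$
The last field has time derivative $O(\lambda^\gamma)+O(\lambda\cdot\lambda^{\gamma-1})$, so $\|u-u^\lambda\|_{\rm en}\le C\lambda^\gamma$. The left side of (4) is at most $2\|u-u^\lambda\|_{\rm en}+\lambda\|z\|_{\rm en}$, which proves (4).

By (4), $\nabla u(\cdot-\tau y)=\nabla V_0f+O(\tau^\gamma)$. Also
$$|A(t-\tau y)-A(t)+\tau yA_t(t)|\le C\tau^{1+\gamma},\qquad \int y\,\eta^{(j)}(y)\,dy=-\mathbf 1_{j=1}.$$
Therefore
$$\Gamma_j=\mathbf 1_{j=1}\,\tau A_t\nabla V_0f+G_jf,\qquad G_jf=O(\tau^{1+\gamma}).$$
Take $B_j=\mathbf 1_{j=1}A_t$. Differentiating $G_0f=\eta_\tau*(A\nabla u)-A\nabla V_0f$ gives
$$\partial_tG_0f=\tau^{-1}\Gamma_1-A_t\nabla V_0f=\tau^{-1}G_1f=O(\tau^\gamma).$$

*Case (W).* Write $u_{tt}-Au_{xx}=p$ with $p=f+A_xu_x-qu$. Use Galerkin approximations in the sine basis and test with $-u_{xxt}$:
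$$\frac d{dt}\int\big(\tfrac12u_{xt}^2+\tfrac12Au_{xx}^2+pu_{xx}\big)dx=\int\big(\tfrac12A_tu_{xx}^2+p_tu_{xx}\big)dx .$$
At each time, $\|p\|_{L^2}\le C$ and $\|p_t\|_{L^2}\le\|f_t\|_{L^2}+C(1+\|u_{xt}\|_{L^2})$. Gronwall's inequality gives $\|u_{xx}\|\le C$. Since $A$ and $A_x$ are Lipschitz in time, $\partial_x\Gamma_j=O(\tau)$. Absorb this term into $F_j$ and take $G_j=0$, $B_j=0$. ∎

The second lemma says that high-frequency inputs can be neglected.

**Lemma 4.** In all cases, $\|S(1-\Pi_K)\|_{L^2\to L^2}\le CK^{-\gamma/2}$.

*Proof.* Let $\|g\|=1$ and let $z=S^*g$, extended by zero. We claim that
$$\|z(\cdot+y)-z\|_{L^2(\mathbb R^n)}\le C|y|^{\gamma/2}.\tag{5}$$
We may assume $|y|\le1$. In case (E), $z$ is bounded in $H^1_0(\Omega)$, and (5) follows.

In case (P), $z$ is bounded in $L^2_tH_0^1\cap H^1_tH^{-1}\cap L^\infty_tL^2$. Spatial shifts cost $C|y|$. Time shifts cost $C|y|^{1/2}$, by the inequality $\|v\|_{L^2}^2\le\|v\|_{H_0^1}\|v\|_{H^{-1}}$ in the interior and the $L_t^\infty L^2$ bound near $t=0,1$.

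In the hyperbolic cases, let $S^\lambda$ be the solution operator with $b$ alone mollified in time at scale $\lambda$. By (2), $\|S-S^\lambda\|_{L^2\to L^2}\le C\lambda^\gamma$. The function $z^\lambda=(S^\lambda)^*g$ has $\|z^\lambda\|\le C$, has zero data at $t=1$, and solves
$$\rho z^\lambda_{tt}-\nabla\cdot(A\nabla z^\lambda)+qz^\lambda=g+\nabla\cdot(b^\lambda z^\lambda).$$
The time-reversed form of (2) and Gronwall's inequality give $\|z^\lambda\|_{\rm en}\le C\lambda^{\gamma-1}$. The left side of (5) is thus at most $C(\lambda^\gamma+|y|^{1/2}\lambda^{\gamma-1})$. Take $\lambda=|y|^{1/2}$.

Periodizing (5) gives
$$\sum_{\mathbf k}|e^{2\pi i\mathbf k\cdot y}-1|^2|\hat z_{\mathbf k}|^2\le C|y|^\gamma\qquad(|y|_\infty\le1).$$
Average over $y\in(-1/K,1/K)^n$. The averaged weight is at least $1$ when $|\mathbf k|_\infty>K$. Hence $\|(1-\Pi_K)S^*\|_{L^2\to L^2}\le CK^{-\gamma/2}$. ∎

## 4. Solutions have bounded local rank

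Put
$$P=\mu\partial_t-\nabla\cdot A\nabla .$$
In the hyperbolic cases $P$ is only an auxiliary operator. In case (E), delete the time variable throughout this section.

A *cutoff* on a box $R=I\times B$ is a smooth function $\chi:\bar R\to[0,1]$ vanishing near the bottom and lateral faces. A function $w\in L^2(R)$ that vanishes for $x\notin\Omega$ is *admissible* if $\chi w\in L^2(I;H_0^1(\Omega\cap B))$ for every cutoff $\chi$.

Suppose $w$ is admissible and $Pw+\beta\cdot\nabla w=F+\nabla\cdot G$ in $I\times(\Omega\cap B)$, where $\beta=0$ or $\beta=b$. If $r\le1$ and $r|\nabla\chi|+\mu r^2|\chi_t|\le C_d$, then testing with $\chi^2w$ gives Caccioppoli's inequality
$$\|\chi\nabla w\|_R\le C\big(r^{-1}\|w\|_R+r\|F\|_R+\|G\|_R\big).\tag{6}$$
When $\beta=0$ one can take $C=C_d\Lambda^2$.

### Homogeneous solutions

Fix a point $(t_0,x_0)$ and let
$$R_r=(t_0-\mu r^2,t_0)\times\big(x_0+(-r,r)^d\big).$$
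Let $\mathcal V_r$ be the space of admissible functions on $R_r$ that satisfy $Pw=0$ for $x\in\Omega$. By (6), it is closed in $L^2(R_r)$.

**Lemma 5.** For every $N$ there is $k_N\le C(d,N)\Lambda^{3d+6}$ with the following property. For all dyadic $2r\le\ell\le1$ there is a bounded map $\Theta:\mathcal V_\ell\to\mathcal V_{2r}$ of rank at most $k_N$ such that
$$\|w-\Theta w\|_{R_r}+r\|\nabla(w-\Theta w)\|_{R_r}\le C(r/\ell)^N\|w\|_{R_\ell}.$$

The point is that $k_N$ does not depend on the ratio $\ell/r$.

*Proof.* We first bound the singular values of a single restriction $T_r:\mathcal V_r\to\mathcal V_{r/2}$:
$$s_k(T_r)\le C_0k^{-1/(d+2)},\qquad C_0=C_d\Lambda^3.\tag{7}$$
By scaling, assume $r=\mu=1$ and $(t_0,x_0)=0$. Let $\Omega'=\Omega\cap(-1,1)^d$. Take a cutoff $\chi$ equal to $1$ on $R_{1/2}$ and supported in $\bar R_{3/4}$. For $w\in\mathcal V_1$, the function $v=\chi w$ satisfies
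$$v_t=\chi_tw+\nabla\cdot(\chi A\nabla w)-\nabla\chi\cdot A\nabla w .$$
So (6) gives
$$\|\nabla v\|_{R_1}+\|v_t\|_{L_t^2H^{-1}(\Omega')}\le C_d\Lambda^3\|w\|_{R_1}.$$

Let $\lambda_i$ be the Dirichlet eigenvalues of $-\Delta$ on $\Omega'$. Domain monotonicity gives $\lambda_i\ge c_di^{2/d}$. Expand $v$ in normalized products of the eigenfunctions with $\cos(\pi jt)$, $j\ge0$. Then
$$\sum_{i,j}\big(\lambda_i+\pi^2j^2/\lambda_i\big)v_{ij}^2\le C_d\Lambda^6\|w\|_{R_1}^2 .$$
A weight can be at most $t$ only if $\lambda_i\le t$ and $j\le t$. There are at most $C_dt^{(d+2)/2}$ such pairs. Truncating the expansion proves (7). In case (E) the weights are the $\lambda_i$, which gives a better exponent.

The restriction $T:\mathcal V_\ell\to\mathcal V_{2r}$ is a product of $p=\log_2(\ell/2r)$ such maps. The product of the first $k$ singular values of an operator is the norm of its $k$-th exterior power, and is therefore submultiplicative. Hence
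$$s_k(T)^k\le\prod_{i\le k}s_i(T)\le\big(C_0^k\,(k!)^{-1/(d+2)}\big)^p .$$
Since $k!\ge(k/e)^k$, the choice $k_N=\lceil e(2^NC_0)^{d+2}\rceil$ gives $s_{k_N}(T)\le2^{-Np}=(2r/\ell)^N$.

Let $\Theta$ be the truncated singular value expansion of $T$, or $\Theta=0$ if $p=0$. The gradient bound follows from (6). ∎

### Inhomogeneous equations

For a bounded operator $T:X\to L^2(D)$, define
$$e_k(T;r)=\inf\big\{\|T-T^0\|:\ f\mapsto(T^0f)|_Q\text{ has rank at most }k\text{ for every }r\text{-cell }Q\big\}.$$
This quantity is nondecreasing in the dyadic number $r$. It satisfies
$$e_{k+k'}(T+T';r)\le e_k(T;r)+e_{k'}(T';r),\qquad e_k(\beta T;r)\le\|\beta\|_\infty\,e_k(T;r)$$
for every bounded measurable multiplier $\beta$. The second property lets $e_k$ replace smoothness in a bootstrap argument.

**Lemma 6.** Let $U:X\to L^2_tH_0^1$ and $F,G:X\to L^2(D)$ be bounded, with $PU=F+\nabla\cdot G$ in $(-\infty,1)\times\Omega$. Let $2r\le\ell\le1$ be dyadic with $\mu\ell^2\le1$, and put $k'=k_N+4\cdot3^dk$. Then
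$$e_{k'}\big((\ell^{-1}U,\nabla U);r\big)\le C\big(\ell\,e_k(F;\ell)+e_k(G;\ell)\big)+\frac Cr\Big(\frac r\ell\Big)^{N-\frac d2-1}\big(\|U\|+\|F\|+\|G\|\big).$$

*Proof.* Write $F=F^0+F^1$ and $G=G^0+G^1$, where $F^0$ and $G^0$ have rank at most $k$ on every $\ell$-cell. For an $\ell$-cell $Q=I\times B$, let $Q^+=I^+\times3B$, where $I^+$ is $I$ together with the preceding interval of the same length.

Let $W_Q(\mathsf f,\mathsf g)$ solve $Py=\mathsf f+\nabla\cdot\mathsf g$ in $I^+\times(\Omega\cap3B)$ with zero boundary and initial data. The energy and Poincaré inequalities give
$$\ell^{-1}\|y\|_{Q^+}+\|\nabla y\|_{Q^+}\le C\big(\ell\|\mathsf f\|_{Q^+}+\|\mathsf g\|_{Q^+}\big).\tag{8}$$
On $Q^+$, decompose
$$Uf=W_Q(F^0f,G^0f)+W_Q(F^1f,G^1f)+w_Q .$$

The first term has rank at most $4\cdot3^dk$ as a function of $f$, because $Q^+$ consists of at most $2\cdot3^d$ cells. We keep it.

We discard the second term. By (8) and the bounded overlap of the boxes $Q^+$, this costs at most $C(\ell\|F^1\|+\|G^1\|)\|f\|_X$ in total.

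The third term satisfies $Pw_Q=0$ and
$$\|w_Q\|_{Q^+}\le C\big(\|Uf\|_{Q^+}+\|Ff\|_{Q^+}+\|Gf\|_{Q^+}\big).$$
For each $r$-cell $Q'\subset Q$, let $(t_0,x_0)$ be the center of its top face. Then $Q'\subset R_r$ and $R_\ell\subset Q^+$. On $Q'$, replace $w_Q$ by $\Theta w_Q$ from Lemma 5. This adds at most $k_N$ to the rank. There are at most $(\ell/r)^{d+2}$ cells $Q'$ in $Q$, so summing squared errors gives the last term of the claim. ∎

Now consider families $T=(T_h)$ of operators. Write $\operatorname{ord}T\ge\sigma$ if for every $\varepsilon>0$ there are $\theta\in(0,\frac14)$, $k$ and $C$ such that
$$e_k(T_h;r)\le Ch^{\sigma-\varepsilon}\qquad\text{for all small }h\text{ and all dyadic }r\le h^{1-\theta}.$$
Here $\theta$ can always be decreased. The following rules are immediate.

- A bound $\|T\|\le Ch^\sigma$ implies $\operatorname{ord}T\ge\sigma$.
- Lower bounds on the order are preserved by finite sums and bounded multipliers.
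- Multiplication by $h^p$ adds $p$ to the order.

Also $\operatorname{ord}\iota\ge1$. Indeed, the cells in question have diameter at most $Ch^{1-2\theta}$, so we may replace $f$ by its cell averages and apply Poincaré's inequality.

If $U,F,G$ are as in Lemma 6 and have norms $O(h^{-2})$, then
$$\operatorname{ord}F\ge\sigma-1\ \text{ and }\ \operatorname{ord}G\ge\sigma\quad\Longrightarrow\quad\operatorname{ord}(h^{-1}U,\nabla U)\ge\sigma .\tag{9}$$
To see this, fix $\varepsilon$ and choose $k$ and $\theta\le\varepsilon$ that work for both $F$ and $G$. Let $\ell$ and $r$ be the largest dyadic numbers not exceeding $h^{1-\theta}$ and $h^{1-\theta/2}$. Then $r\ge h$, $r/\ell\le2h^{\theta/2}$ and $\ell/h\le h^{-\varepsilon}$. Choose $N$ with $(N-\frac d2-1)\theta/2\ge|\sigma|+3$. Lemma 6 gives
$$e_{k'}\big((h^{-1}U,\nabla U);r\big)\le Ch^{\sigma-3\varepsilon},$$
which proves (9).

Define $Z=(\iota,\Phi S)$. This operator collects the quantities that enter the loss $\mathcal E$.

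**Proposition 7.** There is an integer $k$ with $1\le k\le C(d,\gamma)\Lambda^{3d+6}$ such that $e_k(Z;h)\le Ch^{\gamma/3}$ for all small $h$.

*Proof.* In cases (E) and (P),
$$PS=\iota-b\cdot\nabla S-qS .$$
The right side is bounded, so (9) gives $\operatorname{ord}(h^{-1}S,\nabla S)\ge1$. The right side therefore has order at least $1$. A second application of (9) gives $\operatorname{ord}(h^{-1}S)\ge2$, and so $\operatorname{ord}Z\ge1$.

In the hyperbolic cases, Lemma 3 gives
$$\begin{aligned}PV_j={}&\Big[(h\tau)^{-1}V_{j+1}-\rho\tau^{-2}V_{j+2}-b\cdot\nabla V_j-qV_j+\mathbf 1_{j=0}\,\iota+F_j\Big]\\&+\nabla\cdot\big[G_j+\tau B_j\nabla V_0\big].\end{aligned}$$
Both brackets have norm $O(h^{-2})$. Suppose that $\operatorname{ord}(h^{-1}V_j,\nabla V_j)\ge\sigma$ for all $j$. This is true for $\sigma=-1$.

The first bracket then has order at least $\min(\sigma-\kappa,\gamma/2)$, and the second at least $\min(\sigma+\kappa,1+\gamma/2)$. Since $\kappa\ge1-\kappa$, (9) lets us replace $\sigma$ by
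$$\min(\sigma+1-\kappa,\ 1+\gamma/2).$$
Because $\kappa<1$, finitely many steps reach $\sigma=1+\gamma/2$. Hence $\Phi S=(h^{-2}V_0,(h\tau)^{-1}V_1,\tau^{-2}V_2)$ has order at least $\gamma/2$.

In all cases, take $\varepsilon=\gamma/6$ in the definition of order. It remains to bound $k$. The argument uses (9) a number of times bounded in terms of $\gamma$. The values of $\theta$ and $N$ that occur depend only on $d$ and $\gamma$. Each use replaces a rank $k$ by at most $k_N+C_dk$, so the bound follows from Lemma 5. ∎

## 5. Small loss implies small error

Put $Y=(F_0,h^{-1}G_0,\partial_tG_0)$ in the hyperbolic cases. In cases (E) and (P), put $F_0=0$, $G_0=0$ and $Y=0$. In all cases
$$LV_0=\iota+F_0+\nabla\cdot G_0,\qquad \|Y\|\le Ch^{\gamma/2}.$$

For feasible $c$ and any $y_1,\dots,y_m\in L^2(D)$, the Cauchy–Schwarz inequality gives
$$\sum_Q\|y[c_Q]\|_{5Q}^2\le5^nh^{-4a}\sum_i\|y_i\|^2 .\tag{10}$$
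Let $\mathcal E_0$ be the loss computed with the exact responses. Writing $f_Q=f[c_Q]$,
$$\mathcal E_0(c)=\sum_Q\|f_Q-g\|_Q^2+\sum_Q\sum_{Q'\sim Q}\|Z(f_{Q'}-f_Q)\|_{3Q}^2 .$$
Note that $3Q\subset5Q'$ when $Q'\sim Q$. So if the responses have errors at most $\delta$, then (10) gives
$$|\mathcal E(c)^{1/2}-\mathcal E_0(c)^{1/2}|\le Ch^{-2-2a}\delta .\tag{11}$$

**Proposition 8.** Suppose that $\|f_i\|_X\le h^{-a}$ and $\|\tilde u_i-Sf_i\|\le\delta$ for all $i$. For every $g\in L^2(O)$ and every feasible $c$,
$$\Big\|\sum_Q\phi_QJ\tilde u[c_Q]-Sg\Big\|\le C\big(\mathcal E(c)^{1/2}+h^{-3a}\|Y\|+h^{-2-2a}\delta\big).$$

This statement is deterministic and needs no lower bound on $m$.

*Proof.* Let $v_Q=V_0f_Q$ and $w=\sum_Q\phi_Qv_Q$. By (10) and (11), it suffices to show that
$$\|w-Sg\|\le C\big(\mathcal E_0(c)^{1/2}+h^{-3a}\|Y\|\big).\tag{12}$$
The function $w$ has zero boundary and initial data. The product rule gives $Lw-g=\mathsf F+\nabla\cdot\mathsf G$, where
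$$\mathsf G=\sum_Q\big(\phi_QG_0f_Q-v_QA\nabla\phi_Q\big),$$
$$\begin{aligned}\mathsf F={}&\sum_Q\big(\phi_Q(f_Q-g)+\phi_QF_0f_Q-\nabla\phi_Q\cdot G_0f_Q\big)\\&+\sum_Q\big(-\nabla\phi_Q\cdot A\nabla v_Q+(b\cdot\nabla\phi_Q)v_Q+\mathcal T_Qv_Q\big).\end{aligned}$$
Here $\mathcal T_Qv$ is $0$ in case (E), $(\partial_t\phi_Q)v$ in case (P), and $\rho(2\,\partial_t\phi_Q\,v_t+\partial_t^2\phi_Q\,v)$ in the hyperbolic cases.

Fix a cell $Q$. Only indices $Q'\sim Q$ contribute on $Q$. Every derivative of $\sum_{Q'}\phi_{Q'}$ vanishes, and each $v_{Q'}$ appears only against derivatives of $\phi_{Q'}$. We may therefore replace $v_{Q'}$ by
$$v=v_{Q'}-v_Q=V_0\Delta,\qquad\Delta=f_{Q'}-f_Q .$$
This difference satisfies
$$Pv+b\cdot\nabla v=\Delta-qv+\big[h^{-1}v_t-\rho v_{tt}+F_0\Delta+\nabla\cdot G_0\Delta\big],$$
where the bracket is present only in the hyperbolic cases. Applying (6) on $Q^+\subset3Q$ with $r=h$ gives
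$$h^{-1}\|\nabla v\|_Q\le C\big(\|Z\Delta\|_{3Q}+\|Y\Delta\|_{3Q}\big).$$
The function $h^{-2}v$ is a component of $Z\Delta$, and so is $h^{-1}v_t$ in the hyperbolic cases. The bounds on the derivatives of $\phi_{Q'}$ now give
$$\|\mathsf F\|_Q+\|\mathsf G\|_Q\le C\sum_{Q'\sim Q}\Big(\|f_Q-g\|_Q+\|Z(f_{Q'}-f_Q)\|_{3Q}+\|Yf_{Q'}\|_{5Q'}\Big).$$

In the hyperbolic cases $\mathsf G(0)=0$, and $\|\mathsf G_t\|_Q$ obeys the same bound. Indeed, its terms are bounded by constant multiples of $h^{-1}|G_0f_{Q'}|$, $|\partial_tG_0f_{Q'}|$, $h^{-1}|v_t|$ and $h^{-2}|v|$.

Square and sum over $Q$, using (10) with $y_i=Yf_i$. Then (1) or (2), applied to $w-Sg$, gives (12). ∎

## 6. Random inputs make the loss small

We use two standard facts.

- For any orthonormal basis $(\varphi_l)$ of $\mathcal H$, a sample of $\nu$ equals $\sum_l\xi_l\varphi_l$ almost surely in $X$, with independent standard normal $\xi_l$. All moments of its $X$-norm are finite [6, Thms. 3.5.1 and 2.8.5].
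- If $\Xi$ is a $\bar k\times m$ standard Gaussian matrix with $m\ge\bar k\ge2$, then $\mathbb P\{\|\Xi^\dagger\|\ge t\}\le C_mt^{-(m-\bar k+1)}$ [15, Prop. A.3].

**Proposition 9.** Let $Z=Z^0+Z^1$, where $Z^0$ is a fixed bounded operator of rank at most $k$ on every $h$-cell, and $k\ge1$. Let $m\ge5^nk+(d+3)/a$. With probability at least $1-Ch$, we have $\|f_i\|_X\le h^{-a}$ for all $i$, and
$$\min_{c\ \rm feasible}\mathcal E(c)^{1/2}\le C\big(\|g-g'\|+h^{-3a}\|Z^1\|+h^{-2-2a}\delta\big).$$
This holds simultaneously for all $g\in L^2(O)$, all $g'$ with $\|g'\|_{\mathcal H}\le h^{-a}$, and all data with errors at most $\delta$.

*Proof.* The bound on $\|f_i\|_X$ follows from Markov's inequality.

Fix $Q$. The map $f\mapsto(Z^0f)|_{5Q}$ has rank at most $\bar k=5^nk$. Choose an orthonormal basis $(\varphi_l)$ of $\mathcal H$ such that this map annihilates $\varphi_l$ for $l>\bar k$. Write $f_i=\sum_l\xi_{li}\varphi_l$, and let $\Xi_Q=(\xi_{li})_{l\le\bar k,\,i\le m}$.

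With probability at least $1-Ch^{d+3}$, the matrix $\Xi_Q$ has full row rank and $\|\Xi_Q^\dagger\|\le h^{-a}$. By a union bound, this holds for all $Q\in\mathcal Q$ with probability at least $1-Ch$.

On this event, put
$$c_Q=\Xi_Q^\dagger\big(\langle g',\varphi_l\rangle_{\mathcal H}\big)_{l\le\bar k}.$$
Then $c$ is feasible, and $Z^0(f_Q-g')=0$ on $5Q$. By (10) and the bound $\|g'\|_X\le C\|g'\|_{\mathcal H}$,
$$\sum_Q\|Z(f_Q-g')\|_{5Q}^2=\sum_Q\|Z^1(f_Q-g')\|_{5Q}^2\le Ch^{-6a}\|Z^1\|^2 .$$
The first component of $Z$ is $\iota$, and $f_{Q'}-f_Q=(f_{Q'}-g')-(f_Q-g')$. Therefore
$$\mathcal E_0(c)^{1/2}\le C\big(\|g-g'\|+h^{-3a}\|Z^1\|\big).$$
Now apply (11). ∎

**Proof of Theorem 1.** Let $a=\gamma/12$. Take $k$ from Proposition 7, so that $Z=Z^0+Z^1$ with $\|Z^1\|\le Ch^{4a}$. Set
$$m_0=5^{d+1}k+\lceil(d+3)/a\rceil .$$
If $\delta\le h^3$, then $h^{-3a}\|Z^1\|$, $h^{-3a}\|Y\|$ and $h^{-2-2a}\delta$ are all $O(h^a)$. By Propositions 8 and 9, with probability at least $1-Ch$,
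$$\min\mathcal E^{1/2}+\|\hat u(g)-Sg\|\le Ch^a\qquad\text{whenever }\|g\|_{\mathcal H}\le h^{-a}.\tag{13}$$

(a) We may assume that $\delta$ is small, since otherwise the claim is vacuous for large $C$. Since $K^{s+n}\le h^{-a}$, every basis function satisfies $\|g_l\|_{\mathcal H}\le CK^s\le h^{-a}$. There are $(2K+1)^n$ of them. By (13) and Lemma 4,
$$\|\hat S-S\|_{L^2\to L^2}\le CK^{n/2}h^a+CK^{-\gamma/2}\le CK^{-\gamma/2}\le C\delta^{a\gamma/(6(s+n))}=C\delta^\alpha .$$

(b) Use exact data. The failure probabilities are summable over dyadic $h$, so almost surely the event of Proposition 9 holds for all small $h$. For each $g\in\mathcal H$, (13) then shows that $\min\mathcal E\to0$ and $\hat u(g)\to Sg$ as $h\to0$.

If $L'$ produces the same data, it produces the same loss and the same output. Proposition 8, applied to $L'$ with its own constants, gives $\hat u(g)\to S'g$. Thus $S=S'$ on $\mathcal H$, which is dense in $L^2(O)$. ∎

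**Remark (almost Lipschitz stability for smooth inputs).** In cases (E) and (P), suppose that $\nu$ is carried by $H^p(O)$ for an integer $p>4$, and take $X=H^p(O)$. Local polynomial approximation gives $\operatorname{ord}\iota\ge p$, and iterating (9) gives $\operatorname{ord}Z\ge p$. Apply Propositions 8 and 9 with $Y=0$, $a=1$, $\|Z^1\|\le Ch^{p-1}$ and $h\asymp\delta^{1/(p+2)}$. With $m(d,\Lambda,p)$ pairs and probability at least $1-Ch$, we obtain
$$\|\hat u(g)-Sg\|\le C\delta^{(p-4)/(p+2)}\qquad\text{for all }\|g\|_{\mathcal H}\le1.$$
The exponent tends to $1$ as $p\to\infty$.

## 7. Proof of Theorem 2

For $k\ge1$, let $\omega=k\pi$ and
$$b_k=\cos(\omega x)\sin(\omega t),\qquad w_k=\omega^{-1}t^2\sin(\omega x)\sin(\omega t).$$
Write $S_k=S_{b_k}$. As $k\to\infty$, we have the weak limits in $L^2$
$$(\partial_t^2-\partial_x^2)w_k=\sin(\omega x)\big(4t\cos\omega t+2\omega^{-1}\sin\omega t\big)\rightharpoonup0,$$
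$$b_k\partial_xw_k=t^2\cos^2(\omega x)\sin^2(\omega t)\rightharpoonup t^2/4 .$$
Let $z\ne0$ solve $z_{tt}-z_{xx}=-t^2/4$ with zero boundary and initial data. Since $b_kz_x\rightharpoonup0$, the functions $g_k=L_{b_k}(w_k+z)$ are bounded in $L^2$ and tend weakly to $0$. However, $S_kg_k=w_k+z\to z$ strongly.

By the energy estimate, the $S_k$ are uniformly bounded from $L^2$ to $H^1$. In particular each $S_l$ is compact on $L^2$, so $S_lg_k\to0$ for fixed $l$. Therefore
$$\liminf_{k\to\infty}\|S_k-S_l\|_{L^2\to L^2}\ge\frac{\|z\|}{\sup_k\|g_k\|}=:3\varepsilon_0\qquad\text{for every }l.$$
Pass to a subsequence whose members are at mutual distance greater than $2\varepsilon_0$. By Rellich's theorem and a diagonal argument, we may also assume that $S_kf\to S_\infty f$ in $L^2$ for every $f\in L^2$, for some operator $S_\infty$.

When the true operator is $S_k$, answer a query $f$ with $S_\infty f$ if $\|S_kf-S_\infty f\|\le\delta$, and with $S_kf$ otherwise. Compare this with the run that uses the same random seed and receives $S_\infty f$ for every query. Call the output of the latter run $\hat S_\infty$.

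For each seed, the latter run makes finitely many queries, so the two runs coincide for all large $k$. The probability that they differ therefore tends to $0$. The events $\{\|\hat S_\infty-S_k\|_{L^2\to L^2}\le\varepsilon_0\}$ are pairwise disjoint, so their probabilities also tend to $0$. Hence the success probability for $S_k$ tends to $0$. ∎

## 8. Scope and open questions

Like the results in the table, Theorem 1 counts experiments. Each response must be observed on all of $D$, to an accuracy polynomial in the target error. The constants $m_0$ and $\alpha$ are not optimized, and our value of $m_0$ is far too large to guide practice.

We do not know whether $m_0$ can be made independent of the contrast $\Lambda$. Theorem 2 shows that the time regularity of $b$ cannot be dropped. It does not decide whether, when $b=0$, it is enough for $A$ to be Lipschitz in time and measurable in space.
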